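# Prescribing the entire Neumann spectrum of a bounded domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$ and $\varepsilon>0$. We prove that every sequence $0=\mu_0<\mu_1<\dots\to\infty$ with gaps $O(\mu_j^{1-n/2-\varepsilon})$ is the complete spectrum, counted with multiplicity, of the Neumann Laplacian on a bounded connected open subset of $\mathbb R^n$. The exponent $1-n/2$ is optimal. The same density condition suffices for closed sets containing $0$. In particular, a discrete Neumann spectrum determines neither the volume nor the dimension of a domain.

## 1. Introduction

For a bounded domain (connected open set) $\Omega\subset\mathbb R^n$, let $H_\Omega$ be the Neumann Laplacian, defined by the form $\int|\nabla u|^2$ on $H^1(\Omega)$. Which sets are spectra of such operators? The main known results are the following; see [BK] for a survey.

- Colin de Verdière [CdV] prescribed any finite number of initial eigenvalues, with multiplicities allowed when $n\ge3$.
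- Hempel, Seco and Simon [HSS] prescribed the essential spectrum.
- Hempel, Kriecherbauer and Plankensteiner [HKP] prescribed the essential spectrum together with a bounded part of the discrete spectrum.
- Cardone and Khrabustovskyi [CK] inserted small Helmholtz resonators to prescribe finitely many eigenvalues of a waveguide.

Recent results for the Dirichlet problem [HW, CLZ] also concern finitely many eigenvalues.

To our knowledge, all previous constructions of bounded domains leave the discrete spectrum above some finite energy uncontrolled. The obstacle is that every domain contains a ball, which contributes $c\lambda^{n/2}$ modes below $\lambda$. In a finite problem these modes are pushed out of range by shrinking. To prescribe the whole spectrum, every one of them must be moved to an exact position.

**Theorem 1.** *Let $n\ge2$ and $\varepsilon>0$. Let $T\subset[0,\infty)$ be a countable set with $0\in T$ and*
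$$\operatorname{dist}(\lambda,T)=O(\lambda^{1-n/2-\varepsilon})\qquad(\lambda\to\infty).\tag{1.1}$$
*Then there is a bounded domain $\Omega\subset\mathbb R^n$, of arbitrarily small diameter, and an orthonormal basis $(\varphi_t)_{t\in T}$ of $L^2(\Omega)$ with $H_\Omega\varphi_t=t\varphi_t$.*

No regularity or separation of $T$ is assumed.

**Corollary 2.**

1. *Every strictly increasing sequence $0=\mu_0<\mu_1<\dots\to\infty$ with $\mu_{j+1}-\mu_j=O(\mu_j^{-\varepsilon})$ is the Neumann eigenvalue sequence of a bounded planar domain.*
2. *The sequence $(j^p)_{j\ge0}$ is the Neumann eigenvalue sequence of a bounded domain in $\mathbb R^n$ if $0<p<2/n$, and is not if $p>2/n$. Hence Theorem 1 fails for every $\varepsilon<0$.*
3. *Every closed subset of $[0,\infty)$ that contains $0$ and satisfies (1.1) is the spectrum of some $H_\Omega$.*
4. *In every dimension $n\ge2$ there are bounded domains of arbitrarily small volume whose Neumann eigenvalues are exactly $\log1,\log2,\log3,\dots$.*

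The negative part of (2) follows by comparison with the Dirichlet eigenvalues of an inscribed ball, which gives $\mu_j=O(j^{2/n})$. The rest is immediate from Theorem 1.

By Weyl's law the domains necessarily have rough boundary. We do not treat the endpoint $\varepsilon=0$ or prescribed multiplicities.

**Plan.** We start from a cube and insert infinitely many resonators.

- At each scale we surround the existing boundary by a *fence* of *probes*. A Rellich identity shows that the probes detect every eigenfunction (§5).
- Inside each probe we put a *bank* of sharply tuned rooms. Every eigenfunction then has a substantial part of its mass in the banks. Randomizing their volumes breaks the spectrum into clusters of bounded size (§6).
- Inside the banks we put *absorbers*, which move these clusters exactly onto $T$. *Fillers* supply the unused points of $T$ (§7).

The rooms and passages come from [HSS] and the insertion of resonators from [CK]. The use of stable graph spectra comes from [CdV], the comparison of forms on different spaces is in the spirit of [P], and the cluster estimate follows Minami [M]. Apart from textbook facts we use one result.

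**Lemma GV** ([GV, Lemma 2]). *If $A$ is a complex $m\times m$ matrix with $\operatorname{Im}A>0$, then*
$$\int_{\mathbb R^m}\det\operatorname{Im}(\operatorname{diag}(t)-A)^{-1}\,dt\le\pi^m.$$

## 2. Conventions

We may assume $\varepsilon\le1/10$. Put
$$m=\lceil10n/\varepsilon\rceil,\qquad \xi=\frac{\varepsilon}{40n},\qquad\omega=\frac{\xi}{m+3},\qquad\alpha=\frac{\omega}{1000}.$$
Choose $\delta>0$ with $\delta/\alpha$ small in terms of $n$, and put $\sigma=\delta/n$. Then choose, in this order, a large integer $K$, a large integer $D$ and a large number $\Lambda_0$.

Implied constants, and constants $c,C>0$, do not depend on $\Lambda_0$ or on the stage of the construction. In an exponent $C\delta$, the constant depends only on $n$. Quantities $o(1)$ are uniformly small when $\Lambda_0$ is large.

A *system* is a pair of quadratic forms, an energy $E\ge0$ and a mass $M>0$, defining an operator $H$ with compact resolvent. For a Lipschitz domain, $E=\int|\nabla u|^2$ and $M=\int u^2$. Write
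$$q_\lambda=E-\lambda M,\qquad\|u\|_\lambda^2=E(u)+\lambda M(u),\qquad d(\lambda,\mu)=\frac{|\lambda-\mu|}{\lambda+\mu}.$$
A second subscript on a norm restricts it to a set. **From now on, spectral distances are measured in the metric $d$.** The spectral theorem gives:

**(2.1)** If $|q_\lambda(u,v)|\le\zeta\|u\|_\lambda\|v\|_\lambda$ for all $v$, then the spectral part of $u$ at distance $\ge s$ from $\lambda$ has norm at most $(\zeta/s)\|u\|_\lambda$.

A second system, whose form domain is identified with that of the first, is a *$\zeta$-perturbation below $\Lambda$* if
$$|q'_\mu(u)-q_\mu(u)|\le\tfrac12\langle|H-\mu|u,u\rangle+\zeta\|u\|_\mu^2\qquad(0<\mu\le\Lambda).$$

**Lemma 3.** *In this situation, let $G\subset(0,0.9\Lambda)$ consist of at most $m$ eigenvalues of $H$, at distance $\ge s\gg\zeta$ from the others. The eigenvalues of $H'$ with the same indices are within $O(\zeta)$ of them. An eigenfunction with such an eigenvalue $\mu$ lies in the spectral subspace of $G$ up to a relative error $O(\sqrt{\zeta/s})$ in $\|\cdot\|_\mu$. No eigenvalue crosses a point of $(0,\Lambda]$ at distance $>2\zeta$ from the spectrum of $H$.*

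*Proof.* Interpolate the two systems linearly. Let $u$ be an eigenvector of an intermediate system, with eigenvalue $\mu\in(0,\Lambda]$. Testing its equation with $\operatorname{sgn}(H-\mu)u$ gives
$$\langle|H-\mu|u,u\rangle\le2\zeta\|u\|_\mu^2.$$
All assertions follow from this and the continuity of the eigenvalues. ∎

## 3. Resonators

To *insert a resonator* in a ball $B=B(x_0,R)\Subset\Omega$, remove a closed cube $Q$ with centre $x_0$ and side $\ell\ll R$. Then put back boundedly many rooms and passages, keeping the domain connected.

The *rooms* are boxes of bounded aspect ratio. Their volumes $V_i$ satisfy $\max V_i\asymp\ell^n$. A *passage* is a box of width $w$ and length $h\asymp w^{1-\sigma}$. It joins two rooms, or joins room 1 to the exterior of $Q$. Its *neck* consists of the passage and of half-balls at its two mouths, with radius comparable to the smaller adjacent room.

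The necks are disjoint and lie in $2Q$. Each room has a *core*, a ball of volume $\asymp V_i$ away from the necks. Each room also has a free piece of wall, of comparable size, which can be pushed outward.

The *conductance* of a neck is the energy of the function $\chi$ of least energy that equals $0$ and $1$ on the two hemispheres. We use four elementary facts.

**(3.1)** In a box or ball of diameter $\ell'$, the mean of $u$ over a ball, half-ball or hemisphere of radius $s$ differs from its overall mean by $O(s^{1-n/2}\log^{1/2}(2\ell'/s)\|\nabla u\|)$.

**(3.2)** Functions extend from $2Q\setminus Q$ to $2Q$, with separate scale-invariant bounds for $u$ and $\nabla u$.

**(3.3)** For a passage $\Pi$ adjacent to a room $\mathcal R$,
$$\|u\|_\Pi^2\lesssim(w/h)^{1/2}\|u\|^2_{\mathcal R}+h^2\|\nabla u\|^2_{\Pi\cup\mathcal R}.$$
Indeed, integration along $\Pi$ bounds the left side, up to the gradient term, by $h/w$ times the mass in a $w$-cube at the mouth. The Hölder and Sobolev inequalities on an $h$-cube then gain a factor $(w/h)^{3/2}$.

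**(3.4)** For a neck of conductance $c$, $\int\nabla u\cdot\nabla\chi=c(u^+-u^-)$. Here $u^\pm$ are averages over the two hemispheres, with densities bounded relative to normalized area. This follows from Green's formula, reflection and the boundary Harnack inequality.

A linear test function and (3.1) show that $c=(1+o(1))w^{n-1}/h$. Hence $\chi$ agrees with that linear function up to a relative error $o(1)$ in energy.

Define the matrix $A$ of the resonator by
$$\langle Ay,y\rangle=\sum_{\text{necks}}c_{ii'}\Big(\frac{y_i}{\sqrt{V_i}}-\frac{y_{i'}}{\sqrt{V_{i'}}}\Big)^2,$$
where the exterior value is $0$. The resonator has *frequency* $\gamma$ if all eigenvalues of $A$ are $\asymp\gamma$. Then $c_{ii'}\lesssim\gamma\min(V_i,V_{i'})$.

We use three layouts: one room, a row of cubes, and a triangle of three comparable boxes (one on top of two others). In each layout the gaps between facing walls can be chosen independently. Given volumes and conductances can be realized whenever $\gamma\le\ell^{-2+3\delta}$. To do so, take $h=c^{(1-\sigma)/(n-2+\sigma)}$, which is then much smaller than the adjacent rooms, and adjust $w$ by continuity.

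Let $\lambda\ge0$, suppose $R^2(\gamma+\lambda)$ is small, and put
$$\theta=(\ell/R)^n,\qquad\eta=\ell\log(R/\ell)\sqrt{\gamma+\lambda},\qquad\sqrt V=(\sqrt{V_i})_i.$$
For a solution of $(\Delta+\lambda)U=0$ in $B$, let $\Psi(U,y)$ be the following function on the perforated ball. Cut $U$ off to the constant $U(x_0)$ across $4Q\setminus2Q$. Then add $y_i/\sqrt{V_i}$ in room $i$, interpolating by $\chi$ in the necks.

Let $\mathcal K$ be the space of functions with zero trace on $\partial B$ and zero mean on each core. Every $H^1$ function on the perforated ball is uniquely of the form $\Psi(U,y)+v$ with $v\in\mathcal K$.

**Lemma 4.** *Put $\mathcal E=\theta\|U\|_\lambda^2+\eta(\gamma+\lambda)|y|^2$. For $v\in\mathcal K$ we have $\|v\|\lesssim R\|\nabla v\|$ and*
$$\big|q_\lambda(\Psi(U,y))-q_\lambda(U)-\langle(A-\lambda)y,y\rangle+2\lambda U(x_0)\langle\sqrt V,y\rangle\big|\lesssim\mathcal E,$$
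$$|q_\lambda(\Psi(U,y),v)|\lesssim\mathcal E^{1/2}\|\nabla v\|.$$

*Proof.* Poincaré's inequality and (3.1)–(3.3) give the bound on $\|v\|$, and also $\|v\|_{2Q}\lesssim\ell\log(R/\ell)\|\nabla v\|$. Interior estimates give
$$\|U\|^2_{\lambda,4Q}+\|\Psi(U,0)\|^2_{\lambda,4Q}\lesssim\theta\|U\|_\lambda^2.$$
Since $q_\lambda(U,\cdot)$ vanishes on the extension of $v$, both inequalities follow when $y=0$.

The function $\Psi(0,y)$ has energy $\langle Ay,y\rangle$. In $L^2$ it is within $O(\eta|y|)$ of the step function $y_i/\sqrt{V_i}$, and $\Psi(U,0)$ is constant on its support. This gives the first inequality. Finally, (3.4), (3.1) and the bound on $\|v\|_{2Q}$ give
$$|q_\lambda(\Psi(0,y),v)|\lesssim\eta\sqrt{\gamma+\lambda}\,|y|\,\|\nabla v\|.\qquad∎$$

We use the lemma in two ways. Both are local, so they apply to any family of disjoint balls at once.

**Insertion.** Take $\lambda=0$. For $u\in H^1(\Omega)$ write $u=U+u_0$ in $B$, with $u_0\in H^1_0(B)$. Project $\Psi(U,y)$ off $\mathcal K$ in the energy product, and add the image of $u_0$ under a fixed energy isometry of $H_0^1(B)$ onto $\mathcal K$. This defines an isomorphism $J$ from pairs $(u,y)$ onto $H^1$ of the new domain, with $J(u,y)=u$ outside $B$. For $\mu R^2\le1$, Lemma 4 gives
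$$\begin{aligned}q_\mu'(J(u,y))={}&q_\mu(u)+\langle(A-\mu)y,y\rangle-2\mu U(x_0)\langle\sqrt V,y\rangle\\&+O\big((\theta+R\sqrt\mu)\|u\|_{\mu,B}^2+R(\gamma+\mu)^{3/2}|y|^2\big).\end{aligned}\tag{3.5}$$

**Elimination.** Say that $u$ has *residual* $f$ if $q_\lambda(u,\phi)=\int f\cdot(\sqrt\lambda\,\phi,\nabla\phi)$ for all $\phi$. Write $u=\Psi(U,y)+v$ in $B$. Let $\tilde u$ equal $U$ in $B$ and $u$ elsewhere. Testing with $v$ gives $\|\nabla v\|\lesssim\mathcal E^{1/2}+\|f\|_B$.

Now test with functions $\Psi(U',0)$ and $\Psi(0,y')$. It follows that $\tilde u$ has a residual $\tilde f$ on the domain without the resonator, with $\tilde f=f$ outside $B$. With all norms taken over $B$,
$$\begin{aligned}\|U\|_\lambda\lesssim\|u\|_\lambda&\lesssim\|U\|_\lambda+\sqrt{\gamma+\lambda}\,|y|+\|f\|,\\ \|\tilde f\|&\lesssim\|f\|+\theta\|U\|_\lambda+\sqrt{\theta(\gamma+\lambda)}\,|y|,\\ |(A-\lambda)y-\lambda U(x_0)\sqrt V|&\lesssim\sqrt{\gamma+\lambda}\,\big(\|f\|+\sqrt{\eta\theta}\,\|U\|_\lambda\big)+\eta(\gamma+\lambda)|y|.\end{aligned}\tag{3.6}$$
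If $d(\lambda,\operatorname{spec}A)\gtrsim\beta\gg\eta+\sqrt\theta$, this yields
$$\sqrt{\gamma+\lambda}\,|y|\lesssim\beta^{-1}\big(\|f\|+\sqrt\theta\|U\|_\lambda\big),\qquad\|\tilde f\|\lesssim\|f\|+\beta^{-1}\theta\|U\|_\lambda.\tag{3.7}$$

## 4. The schedule

Put $\Lambda_b=\Lambda_0^{(1+\xi)^b}$ for real $b$. Put $L_1=\Lambda_3$, $L_{j+1}=L_j^{1+\delta}$, and
$$\theta_j=L_j^{-\alpha},\quad\beta_j=L_j^{-\delta/100},\quad r_j=L_j^{-1/2-3\delta},\quad\rho_j=r_jL_j^{\delta/(10n)},\quad R_j=\beta_j^2r_j.$$
Thus $\rho_{j+1}\ll R_j\ll r_j\ll\rho_j\ll L_{j+1}^{-1/2}$. The initial domain $\Omega_0$ is a cube of side $L_1^{-1/2}$ centred at the origin.

**Probes.** A probe of generation $j$ and frequency $\gamma$ is a row of $D$ rooms in a ball of radius $R_j$. Its volumes are $V_1=\theta_jR_j^n$ and $V_{i+1}=\beta_j^2V_i$. The neck entering room $i$ has conductance $\gamma V_i$.

Its matrix is tridiagonal, with diagonal entries $\gamma(1+O(\beta_j^2))$ and off-diagonal entries $-\gamma\beta_j$. It satisfies $A\sqrt V=\gamma\sqrt{V_1}\,\mathbf e_1$. The last room is the *chamber*. For a probe $p$, let $e_p$ be the $L^2$-normalized indicator of the core of its chamber.

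**Fences.** To build fence $j$, let $\Gamma_j$ be the set of points of the current domain at distance $\rho_j$ from its boundary. Consider each cube of the lattice $r_j\mathbb Z^n$ that meets $\Gamma_j$, and each frequency $\gamma=L_j(1+\beta_j)^i\in[L_j,L_{j+1})$. In that cube insert $K^n$ probes of that frequency, centred on a cubic grid of spacing $r_j/(2K)$.

There are $O(\beta_j^{-1}\log L_j)$ frequencies, so the grids can be translated to make the doubled balls disjoint.

**Step $b$** ($b=0,1,2,\dots$). Write $\Lambda=\Lambda_b$ and $s_b=\Lambda^{-n/2-\varepsilon/2}$.

1. Insert a bank (§6) in the chamber of each probe with $\Lambda_{b-1/2}\le\gamma<\Lambda_{b+1/2}$.
2. Insert at most $m$ families of absorbers and at most one filler (§7). They lie in bank rooms of frequency in $[\Lambda_{b-1}/2,2\Lambda]$, and they satisfy $A\le2\Lambda$ and $\theta\le s_b$.
3. Build, in order, all remaining fences with $\theta_j\ge\Lambda_{b+1}^{-n/2-1/4}$.

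Steps $0,1,2$ only build fences. Each step inserts boundedly many families. Each family other than a fence will have at most $\Lambda^n$ members, and every resonator will satisfy $\theta\le R^c$.

After each insertion we apply a bi-Lipschitz deformation of distortion at most $s_b$. All objects already constructed are carried along. The total distortion is $o(1)$, so the elementary inequalities above persist. We apply (3.6) in the coordinates in which a resonator was inserted. A later distortion $s$ then adds $O(s\|u\|_{\lambda,B})$ to the residual in $B$.

The schedule has three geometric consequences.

**(G1)** The total distortion after fence $j$ is built is at most $\theta_j^{3/4}$.

**(G2)** For large $D$, the chambers of probes with $\gamma\ge\Lambda_{b-2}$ have diameter at most $\Lambda_b^{-K}$. The fences built by the end of step $b$ have $\rho_{j+1}\ge\Lambda_b^{-n/\alpha}$, so none of them enters these chambers.

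**(G3)** All resonators inserted after fence $j$, together with their balls, lie within $3\rho_{j+1}$ of the boundary as it was just after fence $j$ was built. In particular, if $B$ is a ball of fence $j$, every later ball lies in $\frac12B$ or is disjoint from $B$.

In step $b$, *negligible* means $O(\Lambda_b^{-10n})$.

**Lemma 5.** *Fence $j$ has $n_j\le\rho_j^{1-n}L_j^{\delta/5}$ probes. Hence $O(\lambda^{(n-1)/2+3n\delta})$ probes have frequency at most $\lambda$.*

*Proof.* The boundary of a resonator of size $\ell$ is covered by $O(1+(\ell/\rho_j)^{n-1})$ balls of radius $\rho_j$. By induction,
$$\sum_{i<j}n_i\le\rho_j^{1-n},\qquad\sum_{i<j}n_i(\theta_i^{1/n}R_i)^{n-1}\le1.$$
Consider a family from step $b$ other than a fence. If $\Lambda_b^{-K}\le\rho_j$, it lies within $\rho_j$ of the boundaries of probes. Otherwise it needs $O(\Lambda_b^n(\Lambda_b^{-K}/\rho_j)^{n-1})$ balls.

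So $\Gamma_j$ is covered by $O(\rho_j^{1-n})$ balls of radius $\rho_j$. Each accounts for $O((\rho_j/r_j)^n\beta_j^{-2})=o(L_j^{\delta/5})$ probes. ∎

## 5. The probes detect every eigenfunction

Fix $b\ge3$, and put $\Lambda=\Lambda_b$ and $I_b=[10\Lambda_{b-1},1000\Lambda]$. Let $\Omega^\circ$ be the domain at the *start of step $b-1$*. Call a probe *fresh* if $\gamma\ge\Lambda_{b-3/2}$. The chamber of a fresh probe is still empty in $\Omega^\circ$.

For $\lambda\in I_b$ define $j$ by $L_j\le\lambda<L_{j+1}$, with $j=1$ if $\lambda<L_1$. A probe of generation $i$ is *resonant* if $|\lambda/\gamma-1|\le10\beta_i$.

**Proposition 6.** *Write $x_p=\langle u,e_p\rangle$. Suppose that*
$$(H_{\Omega^\circ}-\lambda)u=f+\sum_{p\text{ fresh}}\pi_pe_p,\qquad|\pi_p|\le\lambda\big(\theta_j^{2/3}|x_p|+F_p\big).$$
*Then*
$$\lambda^{-1/4}\|u\|+\Big(\sum_{p\text{ fresh}}x_p^2\Big)^{1/2}\lesssim\lambda^\alpha\Big[\Big(\sum_{p\text{ resonant}}x_p^2+\sum_pF_p^2\Big)^{1/2}+\lambda^{-3/4}\|f\|\Big].$$

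*Proof.* Let $\mathcal X$ be $\sqrt\lambda$ times the square bracket. Write $\theta,r,\rho,R$ for the parameters of fence $j$, and $\beta=\beta_{j+1}$.

*Step 1: eliminating probes.* Only boundedly many fences of generation $i\ge j-1$ are present. For their probes $R_i^2(\gamma+\lambda)$ is small and $\eta\le\theta_i^{1/n}\ll\beta$. We eliminate them latest first. By (G2), this does not change the function in the chamber of a probe that is still to be eliminated.

For a nonresonant probe we use (3.7). For a resonant one, put $x=y+U(x_0)\sqrt V$. Its last entry is comparable to $x_p$. By (3.6), the equation
$$(A-\lambda)x=\gamma\sqrt{V_1}\,U(x_0)\mathbf e_1$$
holds up to the error given there. The entries of $A-\lambda$ are $O(\beta_i\gamma)$, and those next to the diagonal equal $-\beta_i\gamma$. Solve the rows in the order $D,D-1,\dots,1$. If $\mathfrak f_p$ is the norm of the residual in the ball, we obtain
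$$\begin{aligned}\sqrt\lambda\,|y|&\lesssim\sqrt\lambda|x_p|+\beta^{-1}\big(\mathfrak f_p+\sqrt{\eta\theta_i}\,\|U\|_\lambda\big),\\ \sqrt{\lambda V_1}\,|U(x_0)|&\lesssim\sqrt\lambda|x_p|+\mathfrak f_p+\sqrt{\eta\theta_i}\,\|U\|_\lambda.\end{aligned}\tag{5.1}$$
Including the distortion (G1), each elimination thus multiplies the residual by a constant and adds $O(\theta^{2/3}\|u\|_{\lambda,B})$. For a resonant probe it also adds $O(\sqrt\lambda|x_p|)$. The original norm is bounded by a constant times the sum of the new norm and $\beta^{-1}$ times this residual bound.

If $\lambda<L_1$, eliminate all probes. The spectrum of $\Omega_0$ is at distance $\gtrsim1$ from $\lambda$, so $\|u\|_\lambda\lesssim\beta^{-1}\mathcal X$ and we are done. Assume now $\lambda\ge L_1$.

*Step 2: on the fence.* Let $Z$ be the $10nr$-neighbourhood of $\Gamma_j$, and put $Y=\|u\|_{\lambda,Z}$. Eliminate fence $j$ and everything inside its balls. By (G3), no boundary remains within $\rho/2$ of $\Gamma_j$. In that region the resulting function $\tilde u$ has a residual of norm $O(\mathcal X+\theta^{2/3}Y)$.

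Let $x$ be the centre of a cube of the fence. In $B(x,\rho/3)$ write $\tilde u=u_1+u_2$, where $(\Delta+\lambda)u_1=0$ and $u_2$ has zero trace. Since $\lambda\rho^2$ is small, $\|u_2\|_\lambda$ is bounded by the local residual.

On $B(x,Cr)$, the function $u_1$ agrees with its Taylor polynomial of degree $<K$ up to $O((r/\rho)^K\rho^{-n/2}\|u_1\|)$. The same holds for $r\nabla u_1$. A polynomial of degree $<K$ is controlled by its values on a grid of $K^n$ points. Since $R/r$ and the distortion are $o(1)$, it is also controlled by its means over the boundaries of the $K^n$ balls that carry one resonant frequency in this cube.

The corresponding means of $\tilde u$ are comparable to the numbers $U(x_0)$, which are bounded by (5.1). Sum over the cubes. The overlap is at most $\lambda^{C\delta}$, so for large $K$ we get
$$Y\lesssim\lambda^{C\delta}\big(\theta^{-1/2}\mathcal X+(\theta^{1/6}+\theta^{1/(2n)})Y\big)+\lambda^{-1}\|u\|_\lambda.$$
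Since $\delta\ll\alpha$, it follows that
$$Y\lesssim\lambda^{2\alpha/3}\mathcal X+\lambda^{-1}\|u\|_\lambda.\tag{5.2}$$

Multiply $u$ by a smooth cutoff at scale $r$ that vanishes on the cubes of the fence and equals $1$ outside $Z$. The product is $u_{\rm out}+u_{\rm in}$. Here $u_{\rm in}$ lives between the fence and the older boundary, and $u_{\rm out}$ lives on the other side of the fence.

*Step 3: outside the fence.* By (G3), $v=u_{\rm out}$ has compact support in $\Omega^\circ$. The function $g=(-\Delta-\lambda)v$ is a cutoff of $f$ plus a term supported in $Z$ of norm $O(\lambda^{1/2+C\delta}Y)$. Rellich's identity and the equation give
$$\|\nabla v\|^2=\int g\,\big(x\cdot\nabla v+\tfrac n2v\big),\qquad\lambda\|v\|^2=\|\nabla v\|^2-\int gv.$$
Hence
$$\|u_{\rm out}\|_\lambda\lesssim\lambda^{1/4+C\delta}Y+\|f\|.\tag{5.3}$$

*Step 4: inside the fence.* Eliminate from $u_{\rm in}$ all fences of generation $\ge j-1$. We get a function $v$ on a domain $\Omega^{\rm old}$, all of whose resonators have frequency at most $\lambda^{1-\delta/2}$. Put
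$$\mathfrak f=\mathcal X+\lambda^{C\delta}Y+\theta^{2/3}\|u_{\rm in}\|_\lambda.$$
The residual of $v$ is $O(\mathfrak f)$, and $\|u_{\rm in}\|_\lambda\lesssim\|v\|_\lambda+\beta^{-1}\mathfrak f$. The support of $v$ lies in the union $N$ of the $2\rho$-neighbourhood of $\partial\Omega^{\rm old}$ and the balls of fence $j-1$.

Put $\tau=\lambda^{-1/2-\delta}$. We claim that $N$ fills a fraction at most $\lambda^{-c}$ of every ball of radius $\tau$. There are $O(\log\log\lambda)$ families to consider.

- The boundary of $\Omega_0$ contributes $O(\rho/\tau)=O(\lambda^{-\delta})$.
- A fence $i\le j-2$ contributes $O(\rho/\min(\tau,R_i))$.
- The balls of fence $j-1$ contribute $O(\beta_{j-1})$, because $r_{j-1}\le\tau$.
- Any other family either lies within $\rho$ of the boundaries of probes, or has at most $\rho^{-n/K}$ members. Each member contributes $O(\rho/\tau)$.

This proves the claim.

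Number the families of $\Omega^{\rm old}$ chronologically, with $\Omega_0$ as family $0$. Let $v_l$ be obtained from $v$ by extension (3.2) into the cubes of all families after the $l$th. Then $\|v_l\|_\lambda\le\lambda^{o(1)}\|v\|_\lambda$. Almost every point lies in a box of some family $l$ for which $v=v_l$ at that point. So it suffices to bound $v_l$ on the part of $N$ inside the boxes of family $l$. There are three cases.

*Boxes with all sides at least $\tau$.* Tile them by cells of size $\asymp\tau$. On each cell, the claim and Poincaré's inequality bound the mass in $N$ by $C(\lambda^{-c}\|v_l\|^2+\tau^2\|\nabla v_l\|^2)$.

*Passages with $w<\tau$.* Apply (3.3). Here $w/h\lesssim\tau^\sigma$ and $\lambda h^2\lesssim\lambda^{-\delta}$.

*Rooms with a side shorter than $\tau$.* Let $V$ be the volume of the room. Test the equation of $v$ with the function $\phi$ that is $1$ in the room, linear along its passages and $0$ elsewhere. With norms restricted to the support of $\phi$, this gives
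$$\sqrt{\lambda/V}\,\Big|\int v\phi\Big|\lesssim\sqrt{\gamma/\lambda}\,\|\nabla v\|+\|\text{residual}\|.$$
The passages, and the later cubes inside the room, have volume at most $\lambda^{-c}V$; for the cubes we use $\theta\le R^c$. So the displayed inequality controls the mean of $v_l$ in the room, up to $\lambda^{-c}$ times the local norms of $v$ and $v_l$. Poincaré's inequality controls the deviation from the mean.

Adding the three cases gives
$$\lambda\|v\|^2\lesssim\lambda^{-c}\|v\|_\lambda^2+\lambda^{o(1)}\mathfrak f^2.$$
Also $E(v)\le\lambda\|v\|^2+C\mathfrak f\|v\|_\lambda$. Therefore $\|v\|_\lambda\le\lambda^{o(1)}\mathfrak f$, and so
$$\|u_{\rm in}\|_\lambda\lesssim\lambda^{C\delta}(\mathcal X+Y).\tag{5.4}$$
Every chamber lies in $Z$ or in the region where $u=u_{\rm in}$. The proposition now follows from (5.2)–(5.4). ∎

## 6. Banks

Let $p$ be a probe of generation $j$ and frequency $\gamma$. Put $k=\lceil\sqrt\gamma\,\rceil$ and $V^\circ=\theta_jV_D/k$. The *bank* of $p$ consists of one-room resonators indexed by the integers $i\in[k/2,2k]$, with
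$$c_i=\frac{i\gamma}kV^\circ,\qquad V_i=(1+t_i)V^\circ,\qquad0\le t_i\le1/k.$$
They lie in disjoint balls of volume $\asymp V_D/k$ in the chamber, away from its core and its neck. Their cubes do not depend on $t$. The total volume $\mathfrak o$ of these cubes is $O(\theta_jV_D)$.

We call $i\gamma/k$ the frequency of room $i$, and put $\gamma_i=c_i/V_i$. The normalized indicator of the core of a bank room is a *port*.

Write $\bar u$ for the mean of $u$ over the core of the chamber. The *ideal bank* leaves the chamber empty and adds variables $a_i$, with
$$E=E(u)+\sum c_i(a_i-\bar u)^2,\qquad M=M(u)-\mathfrak o\,\bar u^2+\sum V_ia_i^2.$$

**Lemma 7.** *The systems with the real and the ideal banks of step $b$ can be identified so that, for $\mu\le\Lambda_b^2$, their forms $q_\mu$ differ by a negligible multiple of $\|\cdot\|_\mu^2$. The identification preserves $\bar u$ and the function outside the chambers and their passages. It matches $a_i$ with the core mean in room $i$.*

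*Proof.* Split each form domain into two summands: the functions for which these data vanish, and the energy minimizers with given data. On the first summands $M\lesssim\Lambda_b^{-2K}E$, and we identify them by any energy isometry. We identify the second summands through the data.

Let $E_0$ be the least ideal energy among functions with the given data that are constant on the chambers. Both minimal energies are at most $E_0$.

Conversely, let $u$ have energy $E_*$ in a chamber, its bank and its passage. Let $w,h$ be the dimensions of that passage, and put $N=\lfloor\sqrt{h/w}\rfloor$. Among the $N$ slabs of thickness $w$ nearest the chamber, one has energy at most $E_*/N$. By (3.1) and (3.2), the mean $u^*$ over this slab satisfies
$$|u^*-\bar u|^2\lesssim Nw^{2-n}E_*.$$
Cut $u$ off to $u^*$ across the slab and continue it by this constant. Then add a linear function along the passage so as to reach $\bar u$. The energy in the passage increases by at most $C(w/h)^{1/4}E_*$. By (3.4) and (3.1), $\sum c_i(a_i-\bar u)^2$ is at most the energy in the necks of the bank plus a negligible multiple of $E_*$.

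Since $w/h\lesssim\Lambda_b^{-K\sigma}$, both minimal energies equal $E_0$ up to a negligible relative error. The masses agree to the required accuracy by Poincaré's inequality and (3.3). ∎

**Lemma 8.** *Suppose that at the start of step $b$ at most $\Lambda_b^n$ eigenvalues lie below $100\Lambda_{b-1}$. Then inserting the banks gives a negligible perturbation of $H\oplus\operatorname{diag}(\gamma_i)$ below $30\Lambda_{b-1}$.*

*Proof.* Let $\varphi$ be a normalized eigenfunction with eigenvalue $\lambda\le100\Lambda_{b-1}$. Let $B$ be the ball of a probe $p$ that receives a bank. Then $\gamma\gg\lambda$, and $B$ contains only probes of frequency at least $\gamma$, from boundedly many fences. By (3.5), $\gamma M(v)\lesssim E(v)$ for $v$ supported in $B$.

Take a cutoff $\chi$ whose gradient is supported well inside $B\setminus\frac12B$. There $|\varphi|\lesssim R^{-n/2}$, by (G3) and interior estimates. Testing the equation with $\chi^2\varphi^3$ gives
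$$\gamma\int\chi^2\varphi^4\lesssim E(\chi\varphi^2)\lesssim\lambda\int\chi^2\varphi^4+R^{-n-2}.$$
Hence $|\langle\varphi,e_p\rangle|\lesssim V_D^{1/4}R^{-n}$. This is negligible even after summing over $p$ and $\varphi$.

In the variables $y_i=\sqrt{V_i}(a_i-\bar u)$, the ideal energy is that of $H\oplus\operatorname{diag}(\gamma_i)$. The mass differs by $o(1)(\sum_p\langle u,e_p\rangle^2+|y|^2)$. The part of $u$ below $100\Lambda_{b-1}$ contributes negligibly. On all remaining modes $|H-\mu|\ge\mu$ for $\mu\le30\Lambda_{b-1}$. Now apply Lemma 7. ∎

Return to the notation of §5. Let $\Sigma_b(t)$ be the domain $\Omega^\circ$ with *ideal* banks attached to the probes that receive banks in steps $b-1$ and $b$. One of these bank rooms is *near* $\lambda$ if $|i\gamma/k-\lambda|\le10\gamma/k$.

**Lemma 9.** *For every $t$ and every $\lambda\in I_b$, a unit vector of $\Sigma_b(t)$ with spectral support within $1/\lambda$ of $\lambda$ satisfies*
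$$\mathcal M^2:=\sum_{\rm near}V_ia_i^2\gtrsim\Lambda^{-4\alpha}.$$

*Proof.* Put $z_i=\sqrt{V_i}a_i$. Applying $H-\lambda$ to the vector gives components $f$ and $f_i$ of total norm $O(1)$. The equations are
$$(\gamma_i-\lambda)z_i=\gamma_i\sqrt{V_i}\,\bar u+f_i,\qquad(H_{\Omega^\circ}-\lambda)u=f+\sum\pi_pe_p,$$
$$|\text{core}|^{1/2}\pi_p=\sum_i\sqrt{V_i}(\lambda z_i+f_i)-\mathfrak o(\lambda\bar u+\bar f).$$
Let $\theta_p$ be the parameter $\theta$ of the fence containing $p$. For a room that is not near $\lambda$, the first equation gives
$$|z_i|\lesssim\frac{\sqrt{\theta_p/k}\,|x_p|+|f_i|/\lambda}{d(\gamma_i,\lambda)}.\tag{6.1}$$
Over such rooms in one bank, $\sum d^{-1}\lesssim k\log k$ and $\sum d^{-2}\lesssim k\sqrt\lambda$. Moreover $\theta_p\log k\ll\theta_j^{2/3}$. So the hypothesis of Proposition 6 holds with
$$\Big(\sum F_p^2\Big)^{1/2}\lesssim\lambda^{-1/4}\mathcal M+\lambda^{-3/4}.$$
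Each resonant probe has a near room. The equations of these rooms give
$$\Big(\sum_{p\text{ resonant}}x_p^2\Big)^{1/2}\lesssim\lambda^{\alpha}\big(\lambda^{-1/4}\mathcal M+\lambda^{-3/4}\big).$$
Proposition 6 now bounds both $\|u\|$ and $\lambda^{1/4}(\sum x_p^2)^{1/2}$ by $C\lambda^{2\alpha}(\mathcal M+\lambda^{-1/2})$. By (6.1), the same bound holds for $|z|$. Since the vector has norm one, the lemma follows. ∎

Put $S=\Lambda^{-n/2-\varepsilon/4}$ and $S'=S\Lambda^{10\alpha}$. Call $t$ *good for $b$* if, for every $\lambda\in I_b$, the system $\Sigma_b(t)$ has fewer than $m$ eigenvalues within $S'$ of $\lambda$.

**Lemma 10.** *If the $t_i$ are independent and uniformly distributed, then $t$ is good for $b$ with probability at least $1-\Lambda^{-1}$.*

*Proof.* Fix $\lambda$ and put $z=(1-\mathrm iS')/\lambda$. For a normalized eigenvector $\varphi$ write $\varphi(i)=\sqrt{V^\circ}a_i$. On the rooms near $\lambda$ define
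$$\mathcal G_{ii'}=\sum_\varphi\frac{\varphi(i)\varphi(i')}{z\lambda_\varphi-1}.$$
This is a compression of $(zE-M)^{-1}$. Its imaginary part is positive definite, since no nonzero combination of the $a_i$ vanishes on all nonconstant eigenvectors.

Suppose $m$ eigenvalues lie within $2S'$ of $\lambda$. By Lemma 9, $\operatorname{Im}\mathcal G$ then has $m$ eigenvalues $\gtrsim\Lambda^{-4\alpha}/S'$. So the sum of its principal $m\times m$ minors is $\gtrsim(\Lambda^{-4\alpha}/S')^m$.

The variables $t_i$ enter only through the terms $t_iV^\circ a_i^2$ of $M$. Fix all of them except those of $m$ given rooms. The corresponding submatrix of $\mathcal G$ is $(\mathcal G_0^{-1}-\operatorname{diag}t)^{-1}$, with $\operatorname{Im}(-\mathcal G_0^{-1})>0$. By Lemma GV, each minor has expectation $O(\lambda^{m/2})$.

By Lemma 5 there are $O(\Lambda^{(n-1)/2+3n\delta})$ near rooms. Markov's inequality bounds the probability of the event by
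$$C\big(\Lambda^{n/2+3n\delta+4\alpha}S'\big)^m\le\Lambda^{-m\varepsilon/5}\le\Lambda^{-2n}.$$
Sum over an $S'$-net of $I_b$. ∎

Both $\Sigma_b$ and $\Sigma_{b+1}$ are determined, as functions of $t$, at the start of step $b$. We choose the variables of step $b$ to meet two conditions:

- $t$ is good for $b$;
- the conditional probability of not being good for $b+1$ is at most $1/4$.

By the preceding choice, the first condition fails with probability at most $1/4$. By Lemma 10, the second fails with probability at most $4/\Lambda$. So the choice is always possible.

**Proposition 11.** *Consider the real domain just after the banks of step $b$ are inserted. For each $\lambda\in I_b$, fewer than $m$ eigenvalues lie within $S$ of $\lambda$. On their span,*
$$\sum_{e\text{ port near }\lambda}\langle u,e\rangle^2\gtrsim\Lambda^{-4\alpha}\|u\|^2.\tag{6.2}$$

*Proof.* A function $u$ in this span has residual at most $S\|u\|_\lambda$. Undo, in reverse order, all operations since the start of step $b-1$. That is, replace banks by ideal ones, pull back deformations, and eliminate fences, absorbers and the filler.

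The eliminated resonators have $\theta\lesssim s_{b-1}$ and spectrum at distance $\gtrsim1$ from $\lambda$. Their balls avoid the rooms near $\lambda$. Note that $s_{b-1}\ll S$. By (3.7) and Lemma 7 we obtain a linear map into $\Sigma_b(t)$. It preserves norms up to constants and the near port values up to $O(S\|u\|)$. Its values have relative residual $O(S)$.

By (2.1), projecting onto the eigenvalues within $S'$ of $\lambda$ makes a relative error $O(\Lambda^{-10\alpha})$. The goodness of $t$ and Lemma 9 give the two assertions. ∎

## 7. Moving the eigenvalues onto $T$

Put $\Theta=\Lambda^\omega$ and $\kappa=\Lambda^{-6\alpha}$. During step $b$ we maintain the following conditions. The scale $s$ starts at $s_b$ and stays above $s_b\Theta^{-m-2}\ge s_{b+1}$.

**(I1)** There is a *cut* at distance at least $s$ from the spectrum. Below it lie $O(S^{-1}\log\Lambda)$ positive eigenvalues. They are divided into *groups* of fewer than $m$ elements, each at distance at least $s$ from the rest of the spectrum.

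**(I2)** A group is *tuned* or *untuned*. A tuned group is one simple eigenvalue belonging to $T$. On the span of an untuned group, $\sum_e\langle u,e\rangle^2\ge\kappa\|u\|^2$. The sum is over the ports whose frequency is within $o(1)$ of the group.

**(I3)** There is one Lipschitz vector field $\Xi_t$ for each tuned eigenvalue. Consider the logarithms of the tuned eigenvalues of $(\mathrm{id}+\sum z_t\Xi_t)\Omega$ as functions of $z$. Their Jacobian at $z=0$ has an inverse of $\ell^\infty$ operator norm at most $(Cl)^l$. Here $l=O(b)$ is the number of insertions so far, so $(Cl)^l=\Lambda^{o(1)}$.

An untuned group starts with (6.2). It survives only boundedly many operations, each of which will cost a constant factor in that bound. This is why the bound in (I2) persists.

By (3.5) and Lemma 3, no positive eigenvalue lies below $100\Lambda_2$ after step 2. So the induction starts with the cut $20\Lambda_2$ and no groups.

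### 7.1. Retuning

Each insertion will be a $\zeta$-perturbation of a *model* system, in a range extending beyond the cut. The model will satisfy (I1) at the new scale $s$, and we will have $\zeta\le s\Theta^{-1/5}$. The old tuned eigenpairs are eigenpairs of the model, and the new tuned eigenvalues of the model lie exactly in $T$. We show that a small deformation then restores (I1)–(I3).

For a simple eigenvalue with normalized eigenfunction $\varphi$, the derivative of $\log\lambda$ along $\Xi$ is
$$\lambda^{-1}\int\big((|\nabla\varphi|^2-\lambda\varphi^2)\operatorname{div}\Xi-2\langle D\Xi\,\nabla\varphi,\nabla\varphi\rangle\big).\tag{7.1}$$
The fields introduced in one insertion will have bounded Lipschitz norms and bounded overlap. Hence $\sum z_t\Xi_t$ has Lipschitz norm $O(l\|z\|_\infty)$.

By Lemma 3, an old tuned eigenfunction $\varphi$ and its successor $\varphi'$, both extended by zero, differ by $O(\Theta^{-1/10})$ in $L^2$. Their gradients are also close, because $\Omega'\subset\Omega$ gives
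$$\|1_\Omega\nabla\varphi-1_{\Omega'}\nabla\varphi'\|^2=\lambda+\lambda'-2\lambda'\langle\varphi,\varphi'\rangle.$$
So the old block of the Jacobian changes by $O(\Theta^{-c})$. The new fields are supported in the new cubes $2Q$, where $J(\varphi,0)$ has relative norm $O(\sqrt\theta)$ plus a negligible amount. Their effect on the old eigenvalues is therefore also $O(\Theta^{-c})$.

We check below that the new diagonal block has a bounded inverse. The remaining block has norm $O(l)$. Thus the Jacobian is block triangular up to $O(\Theta^{-c})$, and the bound on its inverse grows by a factor $O(l)$.

By Lemma 3 and (7.1), the Jacobian varies by $O(\Theta^{-c})$ on the ball $\|z\|_\infty\le\zeta\Theta^{1/20}$. The contraction principle gives a $z$ with $\|z\|_\infty\le\zeta\Lambda^{o(1)}$ that puts all tuned eigenvalues exactly on their targets.

This deformation has distortion $o(s)$. It moves the spectral subspaces of the groups by $O(\Theta^{-1/20})=o(\sqrt\kappa)$. We carry the fields along by composition with its inverse. Then (I1)–(I3) hold, after decreasing $s$ by a constant factor.

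### 7.2. Banks and new groups

Lemma 8 allows us to insert the banks and retune. By Proposition 11 we can move the cut to the middle of a gap of length at least $S/m$ in $[20\Lambda,21\Lambda]$.

Divide the eigenvalues between the old and the new cut at all gaps of length at least $S/m$. This gives new untuned groups, each with fewer than $m$ elements and satisfying (6.2).

Call an untuned group *active* if it now contains an eigenvalue at most $\Lambda$. Groups obtained later from active groups are also active.

### 7.3. A round of absorbers

We reduce the largest size of an active untuned group by at least one, while replacing $s$ by $cg$, where $g=s/\Theta$. After $m$ rounds no such group remains.

Call an active untuned group *tight* if its diameter is at most $c_0g$, where $c_0$ is a small constant. Any other active untuned group has a gap of length at least $c_0g/m$, and we simply split it there. Each tight group $G$ receives one absorber. Let $\Pi_G$ be its spectral projection and let $\lambda_G$ be one of its eigenvalues.

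By (1.1), $T$ is $\Lambda^{-n/2-3\varepsilon/4}$-dense in $[\Lambda_{b-1}/4,2\Lambda]$, and this distance is $o(g)$. There are only $o(1/s)$ eigenvalues below the cut. So we can choose points $\lambda_G'\in T\cap[\lambda_G/3,\lambda_G/2]$ at distance at least $s$ from each other and from the spectrum.

**Choice of ports.** We use the ports of frequency in $[\Lambda_{b-1}/2,2\Lambda]$. By Lemma 5 there are $o(1/s)$ of them.

Independently for each $G$, choose a port $e_G$ with probability proportional to $\|\Pi_Ge_G\|^2$. Put $v_G=e_G/\|\Pi_Ge_G\|$. By (I2),
$$\mathbb E\langle v_G,u\rangle^2\le\kappa^{-1}\sum_e\langle e,u\rangle^2.$$
Let $(\lambda_i,\varphi_i)$ be the eigenpairs of the current domain. Form an array whose rows are indexed by the tight groups, and whose columns are indexed by the eigenfunctions and the ports:
$$B_{Gi}=\sum_{\gamma\in\{\lambda_G,\lambda_G'\}}\frac{s\,\langle v_G,\varphi_i\rangle^2}{s+d(\gamma,\lambda_i)},\qquad B_{Ge}=s\,\langle v_G,e\rangle^2.$$
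All row and column sums have expectation $O(\kappa^{-1}\log\Lambda)$. For eigenvalues below the cut this follows from the separation in (I1). For the other entries of a row, use $s\,\mathbb E\|v_G\|^2\le\kappa^{-1}$.

Condition each row on having sum at most $B_0=C\kappa^{-1}\log\Lambda$, an event of probability at least $1/2$. A column sum is then a sum of independent variables in $[0,B_0]$ with total mean $O(B_0)$. Hence $\mathbb E\exp(\text{sum}/B_0)=O(1)$. A union bound gives a choice of ports with the following property.

**(7.2)** All row sums are at most $\Lambda^{7\alpha}$. So are the column sums indexed by ports or by eigenvalues below the cut.

**The absorber.** Let $\psi=(1,1,1)/\sqrt3$, and let $P$ be the projection onto $\psi^\perp$. For a bounded symmetric operator $X$ on $\psi^\perp$, put
$$A=\lambda_G(P+gX)+\lambda_G'\psi\psi^{\mathsf T}.$$
This matrix is positive definite with negative off-diagonal entries. So the unit vector $\nu$ proportional to $A^{-1}\mathbf e_1$ is positive. Its entries and $|P\nu|$ are $\asymp1$. For any total volume $V$, $A$ is the matrix of the triangle with
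$$V_i=V\nu_i^2,\qquad c_{ii'}=-VA_{ii'}\nu_i\nu_{i'},\qquad c_{01}=V\nu_1(A\nu)_1.$$
We put this triangle in the room of $e_G$, with $V$ given by
$$\sqrt V\,|P\nu|=g\,|\text{core}|^{1/2}\|v_G\|.$$

By (7.2), the absorbers in one room take up a fraction $O(g^2\Lambda^{7\alpha}/s)$ of it. Reserve in each bank room $m+1$ disjoint regions away from the core and the neck, one for each round and one for a filler. By dyadic packing, the absorbers fit in disjoint balls in the region of the current round, with $\theta\lesssim g\Lambda^{7\alpha}/\Theta$.

Apply (3.5), and use Poincaré's inequality to replace $U(x_0)$ by the core mean. Up to a relative error $O(g\Lambda^{7\alpha}/\Theta)$, the new system is $H\oplus\bigoplus A_G$ with the additional mass term
$$2g\sum_G\langle u,v_G\rangle\langle\hat\nu_G,y_G\rangle,\qquad\hat\nu=\nu/|P\nu|.\tag{7.3}$$

**The model.** Keep in (7.3) only the terms $2g\langle u,\Pi_Gv_G\rangle\langle P\hat\nu_G,y_G\rangle$. Both $\Pi_Gv_G$ and $P\hat\nu_G$ are unit vectors. The vector $\psi$ decouples and gives the eigenvalue $\lambda'_G\in T$.

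On the block $\operatorname{Ran}\Pi_G\oplus\psi^\perp$, write the eigenvalues as $\lambda_G(1+gx)$. Up to a smooth perturbation of size $O(c_0+g)$, the values of $x$ are $0$, repeated $|G|-1$ times, and the eigenvalues of
$$\begin{pmatrix}0&-1&0\\-1&X_{11}&X_{12}\\0&X_{12}&X_{22}\end{pmatrix}.$$
The characteristic polynomial of this matrix is
$$x^3-(X_{11}+X_{22})x^2+(X_{11}X_{22}-X_{12}^2-1)x+X_{22}.$$
At $(X_{11},X_{12},X_{22})=(0,1,1)$ it is $x^3-x^2-2x+1$, which has three simple nonzero roots. Near this point, $X$ depends smoothly on the coefficients. By the inverse function theorem and the $o(g)$-density of $T$, we can choose $X$ so that the three corresponding eigenvalues of the block lie in $T$.

These three eigenvalues and $\lambda_G'$ are the new tuned eigenvalues. The other $|G|-1$ eigenvalues of the block form an untuned group. The vectors in its span lie within $O(c_0)$ of $\operatorname{Ran}\Pi_G$, and their $u$-components belong to $\operatorname{Ran}\Pi_G$. So the port bound loses only a constant factor. All groups of the model are $cg$-separated.

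**The remainder.** Let $W$ be the discarded part of (7.3). Assign the nominal eigenvalue $\lambda_G$ to $\psi^\perp$, the value $\lambda_G'$ to $\psi$, and $\lambda_i$ to $\varphi_i$. Then $W$ only couples modes whose nominal eigenvalues are at distance at least $s$.

For $\mu\le30\Lambda$, let $N_\mu$ be the diagonal form giving a mode of nominal eigenvalue $\lambda$ the weight $(\lambda+\mu)(g+d(\lambda,\mu))$. The model differs from the nominal diagonal system by $O(g)$ on each block. Hence
$$N_\mu\lesssim\langle|H_{\rm model}-\mu|\,\cdot,\cdot\rangle+g\|\cdot\|_\mu^2.$$
We claim that
$$\mu|W|\lesssim(\Lambda^{7\alpha}/\Theta)^{1/2}N_\mu.\tag{7.4}$$

Suppose first that $\mu\le4\Lambda$. The squared Hilbert–Schmidt norm of $\mu W$ relative to $N_\mu$ is at most
$$Cg^2\sum\frac{\langle v_G,\varphi_i\rangle^2}{(g+d(\gamma,\mu))(g+d(\lambda_i,\mu))},$$
where the sum runs over $G$, $i$ and $\gamma\in\{\lambda_G,\lambda_G'\}$ with $d(\gamma,\lambda_i)\ge s$. By the triangle inequality, each term is at most
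$$\frac{CB_{Gi}}s\Big(\frac1{g+d(\gamma,\mu)}+\frac1{g+d(\lambda_i,\mu)}\Big).$$
If $\lambda_i$ is above the cut, the second summand is $O(1)$ and can be dropped. By separation, the sum of $1/(g+d(\cdot,\mu))$ over all the $\gamma$, or over the eigenvalues below the cut, is $O(1/g+s^{-1}\log\Lambda)=O(1/g)$. By (7.2), the total is $O(g\Lambda^{7\alpha}/s)$, as required.

If $\mu>4\Lambda$, then $d(\gamma,\mu)\gtrsim1$ for every $\gamma$. The port columns in (7.2) give $\|\sum v_Gv_G^{\mathsf T}\|\le\Lambda^{7\alpha}/s$, and the vectors $\Pi_Gv_G$ are orthonormal. So the squared relative operator norm is again $O(g\Lambda^{7\alpha}/s)$. This proves (7.4).

Consequently the real system is a $g\Theta^{-1/4}$-perturbation of the model below $30\Lambda$, as §7.1 requires.

**The new fields.** Pushing out a free wall changes $\log V_i$ at unit rate. Dilating a passage transversally, with a cutoff at scale $w$, changes the logarithm of its conductance at the rate $n-1+o(1)$. Both kinds of fields have Lipschitz norm $O(1)$.

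By the formulas for $V_i$ and $c_{ii'}$, bounded combinations of these fields produce any variation $\dot A=O(\lambda_G)$. Choose four combinations: three for which $\dot A/\lambda_G$ spans the symmetric operators on $\psi^\perp$, and one with $\dot A=\lambda_G\psi\psi^{\mathsf T}$.

On the new cubes $2Q$, a new tuned eigenfunction equals $\Psi(0,y)$ up to a relative error $o(1)$ in $\|\cdot\|_\lambda$. Here $y$ comes from the model eigenvector, and $|(A-\lambda)y|=O(g\lambda)$. So (7.1) equals $\langle\dot Ay,y\rangle/\lambda+o(1)$.

Thus, up to $o(1)$ in the $\ell^\infty$ operator norm, the new diagonal block of the Jacobian is a direct sum of $4\times4$ matrices. These have bounded inverses by the computation of the characteristic polynomial. This completes the round.

### 7.4. Fillers and fences

Fix an enumeration of $T\setminus\{0\}$, and let $t$ be its first element that is not yet tuned. Suppose that $t\le\Lambda/2$ and that $t$ is at distance at least $s$ from the spectrum. Then insert a one-room resonator with $A=t$ and $\theta=\Lambda^{-20n}$ in a reserved region. By (3.5), this gives a negligible perturbation of $H\oplus t$. Its field pushes out the free wall. Then retune.

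Every $t\in T\setminus\{0\}$ is eventually tuned. Otherwise, let $t$ be the first that is not. In late steps the absorbers use no points below $2t$, and no fillers are inserted. So the spectrum below $2t$ stabilizes. Since $s\to0$, the condition for inserting $t$ is eventually met, a contradiction.

Finally, consider the fences built in step $b$. They have $\theta_j\le\Lambda^{-n/2-1/4}$, frequencies $\gg\Lambda$, and negligible $R_j\sqrt\Lambda$. By (3.5), each gives an $O(\Lambda^{-n/2-1/4})$-perturbation of $H\oplus\bigoplus A$ below $30\Lambda$. So we can retune after each of them.

At the time of Proposition 11 there were $O(S^{-1}\log\Lambda)$ eigenvalues below $1000\Lambda$. The later operations add at most comparably many modes in this range, and change the forms by factors $1+o(1)$. By min–max, the hypothesis of Lemma 8 holds in the next step.

This closes the induction. At the end of step $b$, all positive eigenvalues below $\Lambda_b/2$ are tuned.

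## 8. The limit domain

The distortions are summable, so the compositions of the deformations converge to bi-Lipschitz maps. Transport all objects to the limiting coordinates. The domains $\Omega^{(b)}$ at the ends of the steps then decrease. Their transported forms agree with the Euclidean ones up to factors tending to $1$.

Let $\Omega$ be $\Omega_0$ minus the closure of everything removed. Let $\Omega^{[j]}$ be the Lipschitz domain obtained by inserting only the first $j$ fences, together with the finitely many banks, absorbers and fillers belonging to their probes.

Consider the maximal balls among those of the later fences. By (G3) they are disjoint, and all remaining resonators lie in their concentric halves. A maximal ball of fence $i$ lies within $2\rho_i$ of $\partial\Omega^{[j]}$. So these balls form a locally finite family in $\Omega^{[j]}$. By Lemma 5, their total volume tends to $0$ as $j\to\infty$. This has three consequences.

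1. The sets $\Omega^{[j]}\setminus\bigcup\frac12\overline B$ are connected and increase to $\Omega$. Hence $\Omega$ is a bounded domain.
2. $|\Omega^{(b)}\setminus\Omega|\to0$.
3. Restrictions of functions in $\bigcup_jH^1(\Omega^{[j]})$ are dense in $H^1(\Omega)$.

For (3), redefine $u\in H^1(\Omega)$ in each $\frac12B$ by extension from $B\setminus\frac12B$. The change is bounded by a constant times the $H^1$ norm of $u$ on the union of the balls, which tends to $0$.

Let $H_b$ be the transported operator on $\Omega^{(b)}$. For bounded $f$ put $u_b=(H_b+1)^{-1}f$. By (2) and (3), every weak limit of $u_b$ in $H^1(\Omega)$ equals $u=(H_\Omega+1)^{-1}f$. Moreover,
$$\|u_b\|^2_{H^1(\Omega^{(b)})}=\int fu_b+o(1)\longrightarrow\|u\|^2_{H^1(\Omega)}.$$
So the resolvents, extended by zero, converge strongly. Therefore $F(H_b)\to F(H_\Omega)$ strongly for every $F\in C_c(\mathbb R)$.

Let $\varphi_t^{(b)}$ be the normalized eigenfunction of a tuned eigenvalue $t$ at the end of step $b$. For $t=0$ take the normalized constant. With consistent signs, step $b$ changes this function by $O(\Lambda_b^{-c})$ in $L^2$. Hence $\varphi_t^{(b)}\to\varphi_t$, and $(\varphi_t)_{t\in T}$ is orthonormal in $L^2(\Omega)$.

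Fix $F\in C_c(\mathbb R)$ and a bounded $f$. For large $b$, all positive eigenvalues of $H_b$ in the support of $F$ are tuned. All but finitely many points of $T$ in this support are supplied by fillers, at most one in each step. If $t$ is the filler of step $b'$, then $\varphi^{(b)}_t$ stays within $O(\Lambda_{b'}^{-c})$ of the normalized indicator of a room of negligible volume. Thus
$$|\langle f,\varphi_t^{(b)}\rangle|\lesssim\|f\|_\infty\Lambda_{b'}^{-c}\qquad\text{uniformly in }b\ge b'.$$
Dominated convergence in the eigenfunction expansion of $\langle F(H_b)f,f\rangle$ now gives
$$\langle F(H_\Omega)f,f\rangle=\sum_{t\in T}F(t)\langle f,\varphi_t\rangle^2.$$
By density this holds for all $f\in L^2(\Omega)$. Hence $(\varphi_t)_{t\in T}$ is an orthonormal basis and $H_\Omega\varphi_t=t\varphi_t$.

Finally, $\Omega\subset\Omega_0$, whose diameter tends to $0$ as $\Lambda_0\to\infty$. This proves Theorem 1. ∎
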